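# The Stone–Weierstrass theorem for separable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the noncommutative Stone–Weierstrass conjecture in the separable case: if a separable C\*-subalgebra $B$ of a C\*-algebra $A$ separates the pure states of $A$ and the zero functional, then $B=A$. More generally, an element of $A$ belongs to a separable C\*-subalgebra exactly when it takes equal values on every pair of such functionals that the subalgebra does not separate.

## 1. Introduction

Hay [Hay] extends results of Glicksberg and Wells on annihilating measures to operator algebras, using Akemann's open projections in place of a topology. Both tools come from work on the Stone–Weierstrass theorem [Gk, Ak]. Akemann introduced open projections to attack the following conjecture, which goes back to Kaplansky [Ka]. Write $P(A)$ for the set of pure states of $A$.

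> If a C\*-subalgebra $B\subset A$ separates the points of $P(A)\cup\{0\}$, then $B=A$.

**Previous results.** The conjecture is known when $A$ is of type I (Kaplansky [Ka]), and when $A$ is separable and $B$ is nuclear (Sakai [Sa]). The conclusion is also known under two stronger separation hypotheses:

* $B$ separates the weak\* closure of $P(A)\cup\{0\}$ (Glimm [Gl]).
* $A$ is separable and $B$ separates all factor states and $0$ (Longo [Lo] and Popa [P2], building on Anderson and Bunce [AB]).

Teleman [Te] treats the nonseparable factorial version and records that the conjecture itself is open even for separable algebras. The preprint [An] claims the full conjecture, but the proof of its Lemma 2.1 transfers an identity from a state to its atomic approximants without justification. That preprint also claims Arveson's hyperrigidity conjecture, which is false [BD].

**New results.** We settle the separable case.

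**Theorem A.** *Let $B$ be a separable C\*-subalgebra of a C\*-algebra $A$. If $B$ separates $P(A)\cup\{0\}$, then $B=A$.*

**Theorem B.** *Let $B$ be a separable C\*-subalgebra of a C\*-algebra $A$, and let $a\in A$. The following are equivalent.*

1. *$a\in B$.*
2. *In the atomic representation of $A$, the element $a$ lies in the weak closure of $B$.*
3. *$\rho_1(a)=\rho_2(a)$ whenever $\rho_1,\rho_2\in P(A)\cup\{0\}$ agree on $B$.*

We do not settle the nonseparable case. For factors of type III$_1$, the proof uses the recent solution of Connes' bicentralizer problem by Houdayer and Marrakchi [HM], which Zhou [Zh] has reproved independently.

**Outline.** Let $\pi$ be a factor representation of $B$ and let $M=\pi(B)'$. As in Sakai's work, each maximal abelian subalgebra (masa) of $M$ determines a candidate $T$ for $\pi(a)$. The problem is to show that $T$ commutes with all of $M$.

Suppose $\|[T,w^*]\eta\|>c$ for a unitary $w\in M$ and a unit vector $\eta$. We form $g=wuvu$, where $u$ is a random unitary in the masa and $v$ is approximately free from $M$. On the forward orbit $g^k\eta$, the operator $T$ acts as it does at $\eta$. On the backward orbit it acts as $wTw^*$ does at $\eta$. A power of $g$ carries any finite piece of the forward orbit into the backward orbit. Hence a superposition $N^{-1/2}\sum_{k=1}^N\alpha^kg^k\eta$ still witnesses a commutator larger than $c$. We arrange that its state on $B$ is nearly pure. Baire's theorem then gives a pure state at which $a$ cannot be approximated from $B$, a contradiction.

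The use of powers of such a product is inspired by Popa's work on derivations into the compact operators [P3]. The auxiliary matrix algebra in Proposition 4.3 is a finite version of the continuous core, modelled on the energy ladder of [Åb]. The extreme point argument in Section 7 follows de Branges [dB] and Glicksberg [Gk].

## 2. Notation and quoted results

Inner products are linear in the first variable. State spaces $S(B)$ carry the weak\* topology, and "ucp" means unital completely positive.

Let $\psi$ be a faithful normal state on a von Neumann algebra $M$. We write $M_\psi$ for its centralizer, $\sigma$ for its modular group, $\Delta$ for its modular operator, and $\xi$ for its vector in the positive cone of the standard bimodule $L^2(M)$. We have $\xi y=\Delta^{1/2}y\xi$ for $y\in M$, and elements of $M_\psi$ commute with $\xi$. If $y$ is entire for $\sigma$, then
$$\xi y=y^\flat\xi,\qquad y^\flat:=\sigma_{-i/2}(y).$$
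We say that $y$ has *frequencies in* an interval $I$ if $y\xi$ lies in the spectral subspace of $\log\Delta$ for $I$. If $I$ is bounded, such a $y$ is entire. The functionals $\psi(\,\cdot\,y)$ with $y$ entire are norm dense in $M_*$.

We use the following results. All factors in them have separable predual.

**(T1)** [Ta, §IV.8] Let $\pi$ represent a separable C\*-algebra $B$ on a separable Hilbert space. Let $\pi=\int^\oplus\pi_x$ be its decomposition over an abelian von Neumann subalgebra $\mathcal A\subset\pi(B)'$. Then $\mathcal A'\cap\pi(B)'=\int^\oplus\pi_x(B)'$. In particular, $\mathcal A$ is a masa of $\pi(B)'$ if and only if almost every $\pi_x$ is irreducible.

**(T2)** [P1, §3] If $M$ is a factor and $M_\psi'\cap M=\mathbb C$, then $M_\psi$ contains a masa of $M$.

**(T3)** [HI, Theorem A] If moreover $M$ is not of type I and $\mathcal U$ is a free ultrafilter on $\mathbb N$, there is a unitary $v\in(M_\psi)^{\mathcal U}$ such that $M$ and $vMv^*$ are free in $(M^{\mathcal U},\psi^{\mathcal U})$. The tracial case is due to Popa.

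**(T4)** [Co, §§3.4, 4.2] A factor of type III$_\lambda$, $0<\lambda<1$, has a faithful normal state with $\sigma_{2\pi/|\log\lambda|}=\mathrm{id}$. Every such state satisfies $M_\psi'\cap M=\mathbb C$.

**(T5)** [Co, §5.3] A factor $M$ of type III$_0$ is generated by a type II$_\infty$ subalgebra $Q$ satisfying $Z(Q)'\cap M=Q$, together with a unitary normalizing $Q$.

**(T6)** A factor of type III$_1$ has trivial bicentralizer ([HM, Theorem C], [Zh, Corollary B]). Hence it has a faithful normal state with $M_\psi'\cap M=\mathbb C$ [Ha, Theorem 3.1]. The unitary conjugates of this state are norm dense in the normal states [CS].

## 3. Extending representations along a masa

In Sections 3, 5 and 6 we fix a separable unital C\*-algebra $A$, a C\*-subalgebra $B$ containing $1$, and an element $a\in A$. Representations in these sections are unital and act on separable spaces.

For a positive functional $\varphi$ on $B$, put
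$$d(\varphi)=\inf_{b\in B}\ \max\{\rho((a-b)^*(a-b)):\rho\in A^*_+,\ \rho|_B=\varphi\}.$$
Then $d(t\varphi)=t\,d(\varphi)$ for $t\ge0$, and $0\le d\le\|a\|^2$ on $S(B)$. For fixed $b$, the maximum is upper semicontinuous on $S(B)$, by compactness of $S(A)$. Therefore $d$ is upper semicontinuous on $S(B)$. Our standing hypothesis is
$$d(\varphi)=0\quad\text{for every }\varphi\in P(B).\tag{H}$$

Let $\pi$ represent $B$ on $H$ and put $M=\pi(B)'$. For $\eta\in H$, let $\omega_\eta=\langle\pi(\cdot)\eta,\eta\rangle$, a functional on $B$.

A **value** for $\pi$ is an operator $T=\Phi(a)$, where $\Phi:A\to B(H)$ is a ucp extension of $\pi$. If $T$ is a value, so is $wTw^*$ for every unitary $w\in M$. Also, $T\otimes1$ is a value for $\pi\otimes1$.

**Lemma 3.1.** *Let $T,T'$ be values and let $\eta\in H$.*

(a) *$\|(T-T')\eta\|^2\le4d(\omega_\eta)$.*

(b) *If $Y_1,\dots,Y_r\in M$ and $\sum_kY_k^*Y_k=1$, then $\sum_k\|[T,Y_k]\eta\|^2\le4d(\omega_\eta)$.*

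*Proof.* Fix $b\in B$ and let $C_b$ be the maximum in the definition of $d(\omega_\eta)$. Write $T=\Phi(a)$ and $S=T-\pi(b)$. The Schwarz inequality gives $S^*S\le\Phi((a-b)^*(a-b))$. Both $\langle\Phi(\cdot)\eta,\eta\rangle$ and $\sum_k\langle\Phi(\cdot)Y_k\eta,Y_k\eta\rangle$ extend $\omega_\eta$. Hence
$$\sum_k\|Y_kS\eta\|^2=\|S\eta\|^2\le C_b,\qquad \sum_k\|SY_k\eta\|^2\le C_b.$$
Likewise $\|(T'-\pi(b))\eta\|^2\le C_b$. Since $[T,Y_k]=[S,Y_k]$, both assertions follow from the triangle inequality on taking the infimum over $b$. ∎

**Lemma 3.2.** *Let $\mathcal A$ be a masa of $M$.*

(a) *There are finite partitions of unity $\mathcal P_n$ by projections of $\mathcal A$ such that $\sum_{p\in\mathcal P_n}d(\omega_{p\eta})\to0$ for every $\eta\in H$.*

(b) *Some ucp extension of $\pi$ has range in $\mathcal A'$, and exactly one value commutes with $\mathcal A$.*

*Proof.* (a) Write $\mathcal A=L^\infty(X,\mu)$ with $X$ standard, and decompose $\pi$ over $X$. Take increasing finite partitions $\mathcal P_n$ that generate the Borel sets.

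Given $\eta=\int^\oplus\eta_x$, put $d\nu(x)=\|\eta_x\|^2d\mu(x)$. By (T1), the state $\varphi_x$ defined by $\eta_x/\|\eta_x\|$ is pure for $\nu$-almost every $x$. If $p$ is the cell of $\mathcal P_n$ containing $x$, then $\varphi_{n,x}=\omega_{p\eta}/\|p\eta\|^2$ is the $\nu$-average of $y\mapsto\varphi_y$ over that cell.

Martingale convergence, applied to a countable dense subset of $B$, gives $\varphi_{n,x}\to\varphi_x$ almost everywhere. By (H) and upper semicontinuity, $d(\varphi_{n,x})\to0$ almost everywhere. By dominated convergence,
$$\sum_{p\in\mathcal P_n}d(\omega_{p\eta})=\int d(\varphi_{n,x})\,d\nu(x)\longrightarrow0.$$

(b) By Arveson's extension theorem, the ucp extensions of $\pi$ form a nonempty convex set, which is compact in the point-weak topology. The unitary group of $\mathcal A$ acts on it by conjugation. The Markov–Kakutani theorem gives a fixed point, which has range in $\mathcal A'$.

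If two values $T,T'$ commute with $\mathcal A$, then
$$\|(T-T')\eta\|^2=\sum_{p\in\mathcal P_n}\|(T-T')p\eta\|^2\le4\sum_{p\in\mathcal P_n}d(\omega_{p\eta})\longrightarrow0.\qquad∎$$

The next estimate is uniform in the unitaries $m_k$, and this uniformity will be essential.

**Lemma 3.3.** *Let $(p_j)$ be a finite partition of unity by projections of $M$ that commute with a value $T$. Let $q>l\ge1$, and put $u=\sum_jz_jp_j$, where the $z_j$ are independent uniform $q$-th roots of unity. For any nonrandom unitaries $m_1,\dots,m_l\in M$ and any $\eta\in H$,*
$$\mathbb E\,\big\|[T,\ m_lu\cdots m_2u\,m_1u]\,\eta\big\|^2\le4\,l!\sum_jd(\omega_{p_j\eta}).$$
*The same holds with every $u$ replaced by $u^*$.*

*Proof.* For $J=(j_1,\dots,j_l)$ put
$$z_J=z_{j_1}\cdots z_{j_l},\qquad Y_{j_2,\dots,j_l}=m_lp_{j_l}\cdots m_2p_{j_2}m_1,\qquad\zeta_J=[T,Y_{j_2,\dots,j_l}]\,p_{j_1}\eta.$$
Since $T$ commutes with $p_{j_1}$, the vector to be estimated is $\sum_Jz_J\zeta_J$.

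As $q>l$, we have $\mathbb E\,z_J\overline{z_{J'}}=0$ unless $J'$ is a rearrangement of $J$. Each tuple has at most $l!$ rearrangements, so
$$\mathbb E\,\Big\|\sum_Jz_J\zeta_J\Big\|^2\le l!\sum_J\|\zeta_J\|^2.$$
Finally, $\sum Y_{j_2,\dots,j_l}^*Y_{j_2,\dots,j_l}=1$, so Lemma 3.1(b) applies to each vector $p_{j_1}\eta$. The last assertion holds because $u$ and $u^*$ have the same distribution. ∎

## 4. Averaging a normal functional along one unitary

This section concerns only von Neumann algebras. Let $M$ be a factor with separable predual and let $\psi$ be a faithful normal state. Call $(M,\psi)$ **admissible** in each of the following cases:

* $M$ is of type II$_1$ and $\psi$ is the trace;
* $M$ is of type III$_\lambda$, $0<\lambda<1$, and $\sigma_{2\pi/|\log\lambda|}=\mathrm{id}$;
* $M$ is of type III$_1$ and $\psi$ is arbitrary.

A **free net** for $(M,\psi)$ is a net of unitaries $v_i\in M$ such that, for all $k\ge1$ and $x_0,\dots,x_k,y_0,\dots,y_k\in M$,
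$$\|v_i\xi-\xi v_i\|\to0,\tag{F1}$$
$$\psi(x_0v_ix_1\cdots v_ix_k)\to0,\tag{F2}$$
$$\langle x_0v_ix_1\cdots v_ix_k\xi,\ y_0v_iy_1\cdots v_iy_k\xi\rangle\to\prod_{j=0}^k\langle x_j\xi,y_j\xi\rangle.\tag{F3}$$

Subnets of free nets are free. If $u\in M_\psi$ is unitary, then $(uv_iu)$ is again free, because $u\xi=\xi u$. By (F2), for every unitary $w\in M$,
$$(wv_i)^k\to0\quad\text{ultraweakly, for each integer }k\ne0.\tag{4.1}$$

**Lemma 4.1.** *Every admissible pair has a free net.*

*Proof.* It suffices to satisfy any finitely many instances of (F1)–(F3), within any given tolerance, by one unitary. This property of $\psi$ passes to faithful norm limits, by the Powers–Størmer inequality $\|\xi_\psi-\xi_{\psi'}\|^2\le\|\psi-\psi'\|$. By (T4) and (T6), we may therefore assume $M_\psi'\cap M=\mathbb C$.

Then $M_\psi$ is a II$_1$ factor. Conjugate a Haar unitary of $M_\psi$ by the unitary in (T3). This gives a Haar unitary $V\in(M_\psi)^{\mathcal U}$ that is $*$-free from $M$. For $x\in M$ with $\psi(x)=0$ we have
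$$\psi^{\mathcal U}(x_0Vx_1\cdots Vx_k)=0,\qquad\psi^{\mathcal U}(y_k^*V^*\cdots y_1^*V^*\,x\,Vx_1\cdots Vx_k)=0.$$
To see this, write each $x_j,y_j$ as a scalar plus a centered element. Every resulting term is a multiple of an alternating product of centered elements of $M$ and nonzero powers of $V$.

Take $x=y_0^*x_0-\psi(y_0^*x_0)$ and use induction on $k$. This gives the product formula in (F3) exactly for $V$. Now represent $V$ by a sequence of unitaries in $M_\psi$. ∎

**Lemma 4.2.** *Let $(v_i)$ be a free net for $(M,\psi)$. Let $w,y,z\in M$ be entire, with $w$ unitary. Suppose that $f(m)=\langle my\xi,\xi z\rangle$ satisfies $f(1)=0$. Put $g_i=wv_i$ and $\delta=\|w\xi-\xi w\|$. Then, for every $L\ge1$,*
$$\limsup_i\Big\|\frac1L\sum_{k=1}^Lf(g_i^{-k}\,\cdot\,g_i^k)\Big\|\le\|y\xi\|\Big(\delta\sqrt L\,\|\xi z\|+\frac{\|z\|}{\sqrt L}\Big).$$

*Proof.* We drop the index $i$. Moving $\xi$ past one letter at a time and using (F1) gives
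$$\|\xi g^k-(w^\flat v)^k\xi\|\to0\qquad(k\ge1).\tag{4.2}$$

Put $t=\langle w\xi,\xi w\rangle=\langle w\xi,\Delta^{1/2}w\xi\rangle\in[0,1]$, so that $\delta^2=2(1-t)$. We have $g^k\xi z=(wv)^kz^\flat\xi$, while $\xi g^kz$ is asymptotic to $(w^\flat v)^kz^\flat\xi$. By (F3),
$$\lim\|g^k\xi z-\xi g^kz\|^2=2(1-t^k)\|\xi z\|^2\le k\delta^2\|\xi z\|^2.\tag{4.3}$$

Let $\Theta=y\xi z^*$. Then $\|\Theta\|\le\|y\xi\|\|z\|$ and $\langle\Theta,\xi\rangle=f(1)=0$. By (4.3), for $\|m\|\le1$ the number
$$f(g^{-k}mg^k)=\langle mg^ky\xi,\ g^k\xi z\rangle$$
differs from
$$\langle mg^ky\xi,\ \xi g^kz\rangle=\langle m\,g^k\Theta g^{-k},\ \xi\rangle$$
by at most $\delta\sqrt k\,\|y\xi\|\|\xi z\|+o(1)$, uniformly in $m$.

It remains to show that the vectors $g^k\Theta g^{-k}$ are asymptotically orthogonal, for then their average has norm tending to $\|\Theta\|/\sqrt L$. Write $\Theta=y_1\xi$ with $y_1=y(z^*)^\flat$. For $j\ge1$, (4.2) gives
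$$\langle g^j\Theta,\Theta g^j\rangle=\langle(wv)^jy_1\xi,\ y_1(w^\flat v)^j\xi\rangle+o(1).$$
By (F3), this tends to a product whose last factor is $\langle y_1\xi,\xi\rangle=0$. ∎

Lemma 4.2 is useful only when $w$ nearly commutes with $\xi$. We can arrange this after amplifying.

**Proposition 4.3.** *Let $(M,\psi)$ be admissible, with $M\subset B(H)$. Let $w\in M$ be unitary, let $f\in M_*$ satisfy $f(1)=0$, let $S\subset H$ be finite, and let $s>0$. Then there are integers $n,L\ge1$, an invertible diagonal density matrix $D\in\mathbb M_n$, a unit vector $\mathbf e\in\mathbb C^n$, and a unitary $\tilde w\in M\otimes\mathbb M_n$ with the following properties.*

(i) *The pair $(M\otimes\mathbb M_n,\tilde\psi)$ is admissible, where $\tilde\psi=\psi\otimes\operatorname{Tr}(D\,\cdot)$.*

(ii) *$\|\tilde w^*(\eta\otimes\mathbf e)-w^*\eta\otimes\mathbf e\|<s$ for all $\eta\in S$.*

(iii) *Put $\tilde f=f\otimes\langle\,\cdot\,\mathbf e,\mathbf e\rangle$. For every free net $(v_i)$ for $(M\otimes\mathbb M_n,\tilde\psi)$, the unitaries $g_i=\tilde wv_i$ satisfy*
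$$\limsup_i\Big\|\frac1L\sum_{k=1}^L\tilde f(g_i^{-k}\,\cdot\,g_i^k)\Big\|<s.$$

*Proof.* Choose an entire $y\in M$ with $\psi(y)=0$ and $\|f-\psi(\,\cdot\,y)\|<s/2$. Choose $\gamma\in(0,1)$ with $3\sqrt\gamma\,\|y\xi\|<s/2$. The vector of $\tilde\psi$ will be $\tilde\xi=\xi\otimes D^{1/2}$. We first obtain (i) and (ii) with $\tilde w$ entire and
$$\delta\kappa<\gamma,\qquad\text{where }\ \delta=\|\tilde w\tilde\xi-\tilde\xi\tilde w\|,\quad\kappa=\|D^{-1/2}\|.\tag{4.4}$$
In type II$_1$, take $n=1$ and $\tilde w=w$. Suppose now that $M$ is of type III.

*Construction.* Let $K\ge0$ be the Fejér kernel, so that
$$\int K(t)e^{ixt}\,dt=\chi(x):=\max(1-|x|,0).$$
Write $w=e^{ih^0}$ with $h^0$ self-adjoint and $\|h^0\|\le4$. The self-adjoint element $h=\int K(t)\sigma_{t/r}(h^0)\,dt$ has norm at most $4$ and frequencies in $[-r,r]$. It tends strongly to $h^0$ as $r\to\infty$. Fix $r$ such that $\|(e^{-ih}-w^*)\eta\|<s/2$ for $\eta\in S$. Also fix an integer $R$ such that $14R^{-1/2}\|\eta\|<s/2$ for $\eta\in S$.

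For $\varepsilon>0$, to be chosen below, put
$$\ell=\lceil r/\varepsilon\rceil,\qquad n=R\ell,\qquad\mathbf e=n^{-1/2}(1,\dots,1),\qquad D=\frac{\operatorname{diag}(e^{-\varepsilon},\dots,e^{-n\varepsilon})}{\sum_{j=1}^ne^{-j\varepsilon}}.$$
For $k\in\mathbb Z$, let $h_k=\int K(t)e^{-ikt}\sigma_{t/\varepsilon}(h)\,dt$. Then
$$h_k\xi=\chi(\varepsilon^{-1}\log\Delta-k)\,h\xi.$$
So $h_k$ has frequencies in $[(k-1)\varepsilon,(k+1)\varepsilon]$. Moreover $h_k=0$ for $|k|>\ell$, and $\sum_kh_k=h$. Define
$$\tilde h=[h_{j-k}]_{j,k=1}^n=\int K(t)\,\sigma_{t/\varepsilon}(h)\otimes E_t\,dt,\qquad E_t=[e^{-i(j-k)t}]_{j,k=1}^n,$$
and put $\tilde w=e^{i\tilde h}$. Since $E_t\ge0$ and $\int K(t)E_t\,dt=1$, the element $\tilde h$ is self-adjoint and $\|\tilde h\|\le4$.

*Property (ii).* Let $\iota\eta=\eta\otimes\mathbf e$. The $j$-th coordinates of $\tilde h\iota\eta$ and $\iota h\eta$ agree for $\ell<j\le n-\ell$. There are at most $2\ell$ other coordinates, and those of $\tilde h\iota\eta$ depend on at most $4\ell$ coordinates of $\iota\eta$ in total. Hence
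$$\|\tilde h\iota-\iota h\|\le4\big(\sqrt{4\ell/n}+\sqrt{2\ell/n}\big)\le14R^{-1/2}.$$
Differentiating $e^{-it\tilde h}\iota e^{-i(1-t)h}$ in $t$ gives the same bound for $\|e^{-i\tilde h}\iota-\iota e^{-ih}\|$. Thus (ii) holds for every $\varepsilon$.

*Property (i) and (4.4).* The $(j,k)$ matrix unit has frequency $-(j-k)\varepsilon$ for $\operatorname{Tr}(D\,\cdot)$. Therefore $\tilde h$ has frequencies in $[-\varepsilon,\varepsilon]$ for $\tilde\psi$. In particular, $\tilde w$ is entire. Differentiating $e^{it\tilde h}\tilde\xi e^{i(1-t)\tilde h}$ gives
$$\delta\le\|\tilde h\tilde\xi-\tilde\xi\tilde h\|=\|(1-\tilde\Delta^{1/2})\tilde h\tilde\xi\|\le4(e^{\varepsilon/2}-1).$$
Also $\kappa^2\le ne^{n\varepsilon}$ and $n\varepsilon\le R(r+\varepsilon)$. Since $r$ and $R$ are fixed, $\delta\kappa=O(\sqrt\varepsilon)$ as $\varepsilon\to0$.

In type III$_1$, property (i) is automatic, and we choose $\varepsilon$ small enough for (4.4).

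In type III$_\lambda$ with $\lambda<1$, take $\varepsilon=|\log\lambda|$. The modular group of $\tilde\psi$ is trivial at $2\pi/\varepsilon$, so (i) holds. The spectrum of $\log\Delta$ lies in $\varepsilon\mathbb Z$, so $h_k$ has the single frequency $k\varepsilon$. Thus $\tilde h$ lies in the centralizer and $\delta=0$.

*Property (iii), in all cases.* Let $E$ be the projection onto $\mathbb C\mathbf e$. Put $\tilde y=y\otimes ED^{-1/2}$ and $z=1\otimes D^{-1/2}E$. These elements are entire, and
$$\tilde y\tilde\xi=y\xi\otimes E,\qquad\tilde\xi z=\xi\otimes E,\qquad\|z\|\le\kappa.$$
The functional $\langle\,\cdot\,\tilde y\tilde\xi,\tilde\xi z\rangle$ equals $\psi(\,\cdot\,y)\otimes\langle\,\cdot\,\mathbf e,\mathbf e\rangle$. It vanishes at $1$ and lies within $s/2$ of $\tilde f$.

Take $L=\lceil\kappa^2/\gamma\rceil\le2\kappa^2/\gamma$. By (4.4), $\delta\sqrt L+\kappa/\sqrt L\le3\sqrt\gamma$. Lemma 4.2 now gives (iii). ∎

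## 5. Making a state nearly pure while keeping a commutator large

We return to the setting of Section 3. For $b\in B$ and $\varphi\in S(B)$, put
$$W_b(\varphi)=\max\{|\theta(b)-\theta(1)\varphi(b)|:\theta\in B^*,\ 0\le\theta\le\varphi\}.$$
By weak\* compactness, $W_b$ is upper semicontinuous. If $W_b(\varphi)=0$ for a dense set of $b$, then every positive functional below $\varphi$ is a multiple of $\varphi$, so $\varphi$ is pure.

A **frame** $(\pi,\psi,\mathcal A,T)$ consists of:

* a representation $\pi$ of $B$ on $H$, with commutant $M$;
* a state $\psi$ such that $(M,\psi)$ is admissible;
* a masa $\mathcal A$ of $M$ contained in $M_\psi$;
* the value $T$ that commutes with $\mathcal A$.

Let $\mathbb D_n\subset\mathbb M_n$ be the diagonal algebra. If $D\in\mathbb D_n$ and $\psi\otimes\operatorname{Tr}(D\,\cdot)$ is admissible, then
$$(\pi\otimes1,\ \psi\otimes\operatorname{Tr}(D\,\cdot),\ \mathcal A\otimes\mathbb D_n,\ T\otimes1)$$
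is again a frame. This applies in particular to $D=n^{-1}1$.

**Proposition 5.1.** *Let $(\pi,\psi,\mathcal A,T)$ be a frame. Suppose that a unit vector $\eta\in H$ and a unitary $w\in M$ satisfy $\|[T,w^*]\eta\|>c>0$. Let $b\in B$, let $s>0$, and let $O$ be a neighbourhood of $\omega_\eta$ in $S(B)$. Then there are $n\ge1$, a unit vector $\zeta\in H\otimes\mathbb C^n$, and a unitary $w'\in M\otimes\mathbb M_n$ such that*
$$\omega_\zeta\in O,\qquad\|[T\otimes1,w']\zeta\|>c,\qquad W_b(\omega_\zeta)<3s.$$

*Proof.* Put $\varphi=\omega_\eta$ and $\beta=\pi(b)-\varphi(b)1$. Define $f(m)=\langle m\beta\eta,\eta\rangle$ for $m\in M$. Then $f(1)=0$.

**Step 1: amplification.** Apply Proposition 4.3 with $S=\{\eta,T\eta\}$. Use a tolerance at most $s$, and so small that
$$\|[T\otimes1,\tilde w^*](\eta\otimes\mathbf e)\|>c.$$
Replace the frame by its amplification, $\eta$ by $\eta\otimes\mathbf e$, and $w$ by $\tilde w$. This leaves $\varphi$ unchanged and replaces $f$ by $\tilde f$.

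We may thus assume that there is an integer $L$ such that, for every free net $(v_i')$,
$$\limsup_i\Big\|\frac1L\sum_{l=1}^Lf\big((wv_i')^{-l}\,\cdot\,(wv_i')^l\big)\Big\|<s.\tag{5.1}$$

**Step 2: choice of $g$.** Choose $N\ge L$, and then $\varepsilon>0$, such that
$$2\|\beta\|\sqrt{2L/N}<s,\qquad\|[T,w^*]\eta\|-2\sqrt N\varepsilon>c.\tag{5.2}$$
By Lemma 3.2(a), there is a finite partition of unity $(p_j)$ in $\mathcal A$ with
$$4N\,(2N)!\sum_j\big(d(\omega_{p_j\eta})+d(\omega_{p_jw^*\eta})\big)<\varepsilon^2.$$
Let $u$ be the random unitary of Lemma 3.3, with $q=2N+1$. Take a free net $(v_i)$ from Lemma 4.1 and put $g_i=wuv_iu$.

For $1\le k\le N$, the word $g_i^k$ has the form in Lemma 3.3, with $l=2k$. So does
$$g_i^{-k}w=(u^*v_i^*u^*w^*)^{k-1}u^*v_i^*u^*,$$
with $u^*$ in place of $u$. Hence, for every $i$,
$$\mathbb E\sum_{k=1}^N\Big(\|[T,g_i^k]\eta\|^2+\|[T,g_i^{-k}w]\,w^*\eta\|^2\Big)<\varepsilon^2.$$
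For each $i$, choose a realization of $u$ for which this sum is less than $\varepsilon^2$. There are only finitely many realizations. Passing to a subnet, we may assume that the same $u$ is chosen for all $i$.

From now on $u$ is fixed, we write $g=g_i$, and limits are taken along this subnet. With $T'=wTw^*$, we have
$$\|Tg^k\eta-g^kT\eta\|<\varepsilon,\qquad\|Tg^{-k}\eta-g^{-k}T'\eta\|<\varepsilon\qquad(1\le k\le N).\tag{5.3}$$
Since $u\in\mathcal A\subset M_\psi$, the net $(uv_iu)$ is free. By (4.1), $g^k\to0$ weakly for $k\ne0$. By (5.1), the functional
$$\bar f=\frac1L\sum_{l=1}^Lf(g^{-l}\,\cdot\,g^l)$$
satisfies $\limsup\|\bar f\|<s$.

**Step 3: the new vector.** For each $N$-th root of unity $\alpha$, put
$$x_\alpha=N^{-1/2}\sum_{k=1}^N\alpha^kg^k.$$
Then $\frac1N\sum_\alpha x_\alpha^*x_\alpha=1$. Choose contractions $m_\alpha\in M$ with $\bar f(x_\alpha^*m_\alpha x_\alpha)=\|\bar f(x_\alpha^*\,\cdot\,x_\alpha)\|$. The operator $\frac1N\sum_\alpha x_\alpha^*m_\alpha x_\alpha$ is a contraction, so the average of these norms is at most $\|\bar f\|$. For each $i$, we can therefore choose $\alpha$ such that $x=x_\alpha$ satisfies
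$$\|\bar f(x^*\,\cdot\,x)\|\le\|\bar f\|.\tag{5.4}$$

Put $\zeta=x\eta$. Whatever the choices of $\alpha$, we have $x^*x\to1$ weakly. Since $x$ commutes with $\pi(B)$,
$$\|\zeta\|\to1,\qquad\omega_\zeta\to\varphi.\tag{5.5}$$

**Step 4: the commutator stays large.** Put $w'=g^{-N-1}$. The operator $x$ is a combination of $g,\dots,g^N$, and $w'x$ is a combination of $g^{-N},\dots,g^{-1}$. All coefficients have modulus $N^{-1/2}$. By (5.3),
$$\|T\zeta-xT\eta\|\le\sqrt N\varepsilon,\qquad\|Tw'\zeta-w'xT'\eta\|\le\sqrt N\varepsilon.$$
It follows that
$$\|[T,w']\zeta\|\ge\|x(T'-T)\eta\|-2\sqrt N\varepsilon.$$
The vector $(T'-T)\eta=w[T,w^*]\eta$ does not depend on $i$, and $x^*x\to1$ weakly. By (5.2),
$$\liminf\|[T,w']\zeta\|>c.\tag{5.6}$$

**Step 5: the state is nearly pure.** For $1\le l\le L$, put $x_l=\alpha^lxg^l$. Then
$$x_l-x=N^{-1/2}\Big(\sum_{k=N+1}^{N+l}\alpha^kg^k-\sum_{k=1}^l\alpha^kg^k\Big).$$
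For any fixed $\eta'\in H$, the vectors $g^k\eta'$ are asymptotically orthogonal. Hence $\|x\eta'\|$ and $\|x_l\eta'\|$ tend to $\|\eta'\|$, while $\|(x_l-x)\eta'\|\to\sqrt{2l/N}\,\|\eta'\|$.

Apply this with $\eta'=\eta$ and $\eta'=\beta\eta$ to compare
$$f(x^*mx)=\langle mx\beta\eta,x\eta\rangle\quad\text{and}\quad\bar f(x^*mx)=\frac1L\sum_{l=1}^L\langle mx_l\beta\eta,x_l\eta\rangle.$$
They differ by at most $2\|\beta\|\sqrt{2L/N}+o(1)$, uniformly for $\|m\|\le1$. By (5.2) and (5.4),
$$\limsup\|f(x^*\,\cdot\,x)\|\le2s.$$

Every functional $\theta$ on $B$ with $0\le\theta\le\omega_\zeta$ has the form $\langle m\pi(\cdot)\zeta,\zeta\rangle$ with $m\in M$ and $0\le m\le1$. For such $\theta$,
$$\theta(b)-\theta(1)\varphi(b)=\langle m\beta x\eta,x\eta\rangle=f(x^*mx).$$
Together with (5.5), this gives $\limsup W_b(\omega_{\zeta/\|\zeta\|})\le2s$. By (5.5) and (5.6), the vector $\zeta/\|\zeta\|$ and the unitary $w'$ have all three required properties for large $i$. ∎

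## 6. Factor representations

**Theorem 6.1.** *Assume (H). Let $\pi$ be a factor representation of $B$, and let $T$ be a value that commutes with some masa of $M=\pi(B)'$. Then $T\in\pi(B)''$.*

*Proof.* It suffices to find one value in $\pi(B)''$. Such a value commutes with every masa of $M$, so it equals $T$ by Lemma 3.2(b).

**Types II$_1$ and III$_\lambda$, $0<\lambda\le1$.** By (T2), (T4), (T6) and Lemma 3.2, there is a frame $(\pi,\psi,\mathcal A,T_0)$. Suppose that $T_0\notin M'$.

For $c>0$, let $G\subset S(B)$ consist of the states $\omega_\zeta$, where $\zeta$ is a unit vector in some $H\otimes\mathbb C^n$ and
$$\|[T_0\otimes1,w]\zeta\|>c\quad\text{for some unitary }w\in M\otimes\mathbb M_n.$$
Fix $c$ for which $G$ is nonempty, and let $F$ be the weak\* closure of $G$. By Lemma 3.1(b), $d\ge c^2/4$ on $G$. By upper semicontinuity,
$$d\ge c^2/4\quad\text{on }F.\tag{6.1}$$

For $b\in B$ and $k\ge1$, the set $\{\varphi\in F:W_b(\varphi)<1/k\}$ is open in $F$. It is dense in $F$ by Proposition 5.1, applied to the amplifications of our frame.

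Let $b$ range over a countable dense subset of $B$, and $k$ over the positive integers. By Baire's theorem, these sets have a common point in the compact space $F$. That point is a pure state, so (6.1) contradicts (H). Thus $T_0\in M'=\pi(B)''$.

**Types I and II$_\infty$.** Here $\pi\cong\pi_0\otimes1$, where $\pi_0(B)'$ is $\mathbb C$ or a II$_1$ factor. There is a value $T_0\in\pi_0(B)''$: trivially in the first case, and by the preceding argument in the second. Then $T_0\otimes1$ is a value in $\pi(B)''$.

**Type III$_0$.** Take $Q$ and a normalizing unitary $U$ as in (T5). Let $\mathcal A$ be a masa of $Q$. It contains $Z(Q)$, so it is a masa of $M$. By Lemma 3.2, choose a ucp extension $\Phi:A\to\mathcal A'\subset Z(Q)'$, and put $T_0=\Phi(a)$.

Decompose over $Z(Q)$. By (T1), $Q=\int^\oplus\pi_x(B)'$. This is the central decomposition of $Q$, so almost every $\pi_x(B)'$ is a II$_\infty$ factor. We also have $\mathcal A=\int^\oplus\mathcal A_x$, with $\mathcal A_x$ a masa of $\pi_x(B)'$ almost everywhere.

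Since $A$ is separable, $\Phi$ decomposes into ucp extensions $\Phi_x:A\to\mathcal A_x'$ of $\pi_x$. By the II$_\infty$ case, $\Phi_x(a)\in\pi_x(B)''$ almost everywhere. Thus $T_0$ commutes with $Q$.

The value $UT_0U^*$ also commutes with $Q$, and hence with $\mathcal A$. By Lemma 3.2(b), it equals $T_0$. So $T_0$ commutes with $Q$ and $U$, which generate $M$. ∎

## 7. Proofs of the main theorems

The first lemma is standard.

**Lemma 7.1.** *Let $1\in B\subset A$, and suppose that $B$ separates $P(A)$. Then every irreducible representation of $A$ is irreducible on $B$, and (H) holds for every $a\in A$.*

*Proof.* Let $\pi$ be an irreducible representation of $A$. Suppose that $\pi(B)'$ contains a nonscalar unitary $u$, and choose a unit vector $\eta$ with $u\eta\notin\mathbb C\eta$. Then $\eta$ and $u\eta$ define distinct pure states of $A$ that agree on $B$, a contradiction.

Now let $\varphi\in P(B)$. Its state extensions form a closed face of $S(A)$, whose extreme points are pure. By separation and the Krein–Milman theorem, this face is a single pure state $\rho$. The GNS representation of $\rho$ is irreducible on $B$, so its cyclic vector is also cyclic for $B$. Hence $d(\varphi)=\inf_{b\in B}\rho((a-b)^*(a-b))=0$. ∎

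**Proposition 7.2.** *If $1\in B\subset A$, the algebra $B$ is separable, and $B$ separates $P(A)$, then $B=A$.*

*Proof.* Pure states extend to pure states, so $B$ separates the pure states of $C^*(B,a)$ for each $a\in A$. We may therefore assume that $A$ is separable.

Suppose $B\ne A$. The hermitian functionals of norm at most one that annihilate $B$ form a nonzero, symmetric, weak\* compact convex set. Choose an extreme point $f$; it has norm one.

Let $(\pi,H,\Omega)$ be the GNS representation of the state $f_++f_-$. There is a self-adjoint contraction $h\in\pi(A)'$ such that $f=\hat f\circ\pi$, where
$$\hat f(x)=\langle xh\Omega,\Omega\rangle\qquad(x\in\pi(A)'').$$
The normal functional $\hat f$ vanishes on $\pi(B)''$.

Let $\mathcal A$ be a masa of $\pi(A)'$. By (T1) and Lemma 7.1, it is also a masa of $M=\pi(B)'$.

We claim that $M$ is a factor. Suppose that $p\ne0,1$ is a central projection of $M$. Then $p\in\mathcal A\subset\pi(A)'$ and $p\in\pi(B)''$, so $p$ is central in $\pi(A)''$. Put $t=\|p\Omega\|^2\in(0,1)$. The functionals
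$$f_1=\hat f(p\,\pi(\cdot)),\qquad f_2=\hat f((1-p)\pi(\cdot))$$
are hermitian, annihilate $B$, and have sum $f$. Their norms are at most $t$ and $1-t$, respectively. Extremality gives $f_1=tf$, so $\hat f(px)=t\hat f(x)$ on $\pi(A)''$. Replacing $x$ by $px$ gives $f_1=0$, and hence $f=0$. This contradiction proves the claim.

For every $a\in A$, the operator $\pi(a)$ is a value for $\pi|_B$ that commutes with $\mathcal A$. By Lemma 7.1 and Theorem 6.1, $\pi(a)\in\pi(B)''$. Thus $f(a)=0$ for every $a$, a contradiction. ∎

**Proof of Theorem B.** The implication (1)⇒(2) is trivial. The implication (2)⇒(3) holds because pure states are vector states in the atomic representation.

For (3)⇒(1), adjoin a new unit to $A$ and add it to $B$. The pure states of the unitization are the canonical extensions of the members of $P(A)\cup\{0\}$. So we may assume that $1\in B\subset A$.

Let $\pi_{\rm at}$ be the atomic representation of $A$, and consider the C\*-algebra
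$$C=\{x\in A:\pi_{\rm at}(x)\in\pi_{\rm at}(B)''\}.$$
Suppose two pure states of $C$ agree on $B$. Extend them to pure states of $A$. By (2)⇒(3), they agree on $C$. Thus $B$ separates $P(C)$, and Proposition 7.2 gives $C=B$.

It remains to show that an element $a$ satisfying (3) lies in $C$. Let $\pi_1,\pi_2$ be irreducible representations of $A$, and let $v$ be a partial isometry intertwining their restrictions to $B$. For every unit vector $\eta$ in the initial space of $v$, the pure states defined by $\eta$ and $v\eta$ agree on $B$. By (3),
$$v^*\pi_2(a)v=v^*v\,\pi_1(a)\,v^*v.$$
Taking $\pi_1=\pi_2$ and $v$ unitary shows that $\pi_j(a)\in\pi_j(B)''$. For general $v$, the operators $\pi_1(a)$ and $\pi_2(a)$ therefore commute with $v^*v$ and $vv^*$, respectively. The displayed identity becomes $\pi_2(a)v=v\pi_1(a)$.

By polar decomposition, the same holds for every bounded intertwiner of the restrictions. Applying this to the matrix entries of operators in $\pi_{\rm at}(B)'$ gives $a\in C=B$. ∎

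**Proof of Theorem A.** If $B$ separates $P(A)\cup\{0\}$, then every $a\in A$ satisfies condition (3) of Theorem B. ∎

## 8. A remark on the strict topology

In view of [Hay], one may ask for a multiplier version: must a separable C\*-subalgebra of $M(C)$ that separates $P(C)\cup\{0\}$ be strictly dense? A classical example shows that it need not be.

Let $\mathbb F_2=\langle s,t\rangle$ and $C=C(\mathbb T,\mathcal K(\ell^2(\mathbb F_2/\langle s\rangle)))$. The representations induced from the characters of $\langle s\rangle$ form a $*$-strongly continuous field, so they define a homomorphism $C^*(\mathbb F_2)\to M(C)$. By Mackey's criterion [Ma], they are irreducible and pairwise inequivalent. Hence the image separates $P(C)\cup\{0\}$.

Their direct integral is the regular representation. There the image generates a II$_1$ factor, while $C$ generates a type I algebra. So the image is not strictly dense.

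Thus information about a single decomposition into irreducibles cannot suffice for Theorem A. In our proof, hypothesis (H) is applied a second time, to the new pure state produced by Baire's theorem.
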